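\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Dp}{\mathcal{D}^{1,p}(\R^n)}
\newcommand{\ps}{p^\ast}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Sharp stability with and without bubbling]{On the anisotropic critical $p$-Laplace equation: sharp stability with and without bubbling}
\author{Claude}
\date{Autonomous unpublished manuscript}
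\subjclass[2020]{Primary 35B33, 35B35, 35J62; Secondary 35J92}
\keywords{Anisotropic $p$-Laplacian, Struwe's decomposition, bubbling, sharp stability}

\begin{abstract}
We give a sharp quantitative form of Struwe's decomposition for the anisotropic critical $p$-Laplace equation in $\R^n$, for every $1<p<n$ and any number of bubbles. Let $\Gamma$ be the dual norm of the residual of a non-negative function whose energy is close to that of $k$ bubbles. We prove that its gradient distance from the sums of $k$ bubbles is at most $C\Gamma^{1/\max\{1,p-1\}}$ if $k=1$, and at most $C\Gamma^{1/p}$ if $k\geq2$. The interaction between the bubbles is at most $C\Gamma$. The first exponent is always optimal. The second is optimal, in every dimension, whenever the operator is nonlinear. For $k\geq 2$ the result is new also for the Euclidean $p$-Laplacian with $p\ne2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
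\tableofcontents

\section{Introduction}

Let $1<p<n$, let $\ps=\frac{np}{n-p}$, and let $H$ be a norm on $\R^n$ with dual norm $H_0$. We study the equation
\begin{equation}\label{eq:crit}
\Delta_p^H u+u^{\ps-1}=0\quad\text{in }\R^n,\qquad \Delta_p^Hu\coloneqq\diver a(\nabla u),\qquad a\coloneqq\tfrac1p\nabla H^p,
\end{equation}
in the space $\Dp=\{u\in L^{\ps}(\R^n)\mid \nabla u\in L^p(\R^n)\}$. It is the Euler--Lagrange equation of the sharp Sobolev inequality $S_p\|u\|_{\ps}\le\|H(\nabla u)\|_p$ of Cordero-Erausquin, Nazaret \& Villani~\cite{cnv}. Ciraolo, Figalli \& Roncoroni~\cite{cfr} proved that its positive solutions in $\Dp$ are the \emph{bubbles}
\begin{equation}\label{eq:bubble}
U[z,\lambda](x)\coloneqq\left(\frac{\lambda^{\frac1{p-1}}\,n^{\frac1p}\big(\frac{n-p}{p-1}\big)^{\frac{p-1}{p}}}{\lambda^{\frac p{p-1}}+H_0^{\frac p{p-1}}(x-z)}\right)^{\frac{n-p}p},\qquad z\in\R^n,\ \lambda>0.
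\end{equation}
Each of them has energy $\int H^p(\nabla U[z,\lambda])\,dx=S_p^n$.

We measure how far a non-negative $u\in\Dp$ is from solving~\eqref{eq:crit} by
\[
\Gamma(u)\coloneqq\sup\left\{\int_{\R^n}\la a(\nabla u),\nabla\phi\ra-u^{\ps-1}\phi\,dx\ \Big|\ \phi\in\Dp,\ \|\nabla\phi\|_p\le1\right\}.
\]
Suppose that, for an integer $k\ge1$,
\begin{equation}\label{eq:energy}
\Big(k-\frac12\Big)S_p^n\le\int_{\R^n}H^p(\nabla u)\,dx\le\Big(k+\frac12\Big)S_p^n .
\end{equation}
Our aim is to find the best power of $\Gamma(u)$ that controls
\[
\mathrm d_k(u)\coloneqq\inf\left\{\Big\|\nabla\Big(u-\sum_{i=1}^kU_i\Big)\Big\|_p\ \Big|\ U_1,\dots,U_k\text{ are bubbles}\right\}.
\]

\subsection{The Euclidean setting: earlier results}
For the Euclidean norm, $\mathrm d_k(u)\to0$ as $\Gamma(u)\to0$ by the theorem of Struwe~\cite{struwe} and its extension to $p\neq 2$, for which we refer to Mercuri \& Willem~\cite{mw}.

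For $p=2$ the optimal rates are known. Ciraolo, Figalli \& Maggi~\cite{cfm} obtained a linear estimate for $k=1$. Figalli \& Glaudo~\cite{fg} extended it to $k\ge2$ when $n\le5$, and showed that it fails when $n\geq 6$. Deng, Sun \& Wei~\cite{dsw} then found the rates $\Gamma|\log\Gamma|^{1/2}$ for $n=6$ and $\Gamma^{\frac{n+2}{2(n-2)}}$ for $n\ge7$.

For $p\ne2$, the estimates we know of concern a single bubble. Ciraolo \& Gatti~\cite{cg} used a $P$-function to prove stability with a non-sharp exponent. Liu \& Zhang~\cite{lz}, building on Figalli \& Zhang~\cite{fz}, proved the sharp bound $\mathrm d_1(u)^{\max\{1,p-1\}}\le C\,\Gamma(u)$. Related results for the affine and the trace Sobolev inequalities are due to Frank, Li \& Yang~\cite{fly} and to Yu \& Zhou~\cite{yz}.

\subsection{The anisotropic setting}
Throughout the paper we work under the hypotheses of Antonini, Ciraolo \& Gatti~\cite{acg}. Thus $H\in C^{3,\gamma}(\R^n\setminus\{0\})$ for some $\gamma\in(0,1)$, and there are $0<\lambda_H\le\Lambda_H$ with
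\begin{equation}\label{eq:ell}
\lambda_H\,\mathrm{Id}\le\tfrac12\nabla^2H^2(\xi)\le\Lambda_H\,\mathrm{Id}\quad\text{for all }\xi\ne0 .
\end{equation}
We define the \emph{interaction} of $U_i=U[z_i,\lambda_i]$ and $U_j=U[z_j,\lambda_j]$, where $\lambda_j\le\lambda_i$, by
\[
Q_{ij}=Q_{ji}\coloneqq\Big(\frac{\lambda_j}{\lambda_i}\Big)^{\frac{n-p}p}\Big(1+\frac{|z_i-z_j|}{\lambda_i}\Big)^{-\frac{n-p}{p-1}}\in(0,1].
\]
It tends to zero exactly when $\max\big\{\frac{\lambda_i}{\lambda_j},\frac{\lambda_j}{\lambda_i},\frac{|z_i-z_j|^2}{\lambda_i\lambda_j}\big\}\to\infty$. The following qualitative statement is therefore contained in~\cite[Theorem~1.2]{acg}. It is the only result of that paper which we use.

\begin{theoremA}
Let $u_m\in\Dp$ be non-negative, satisfy~\eqref{eq:energy}, and have $\Gamma(u_m)\to0$. Along a subsequence there are bubbles $U_1,\dots,U_k$, depending on $m$, such that
\begin{equation}\label{eq:struwe}
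\Big\|\nabla\Big(u_m-\sum_{i=1}^kU_i\Big)\Big\|_p\to0\qquad\text{and}\qquad Q_{ij}\to0\quad\text{for }i\ne j .
\end{equation}
\end{theoremA}

The quantitative result of~\cite[Theorem~1.3]{acg} concerns positive solutions of
\begin{equation}\label{eq:kappa}
\Delta_p^Hu+\kappa(x)u^{\ps-1}=0\quad\text{in }\R^n,
\end{equation}
with $0<\kappa\in L^\infty\cap C^{1,1}_{\rm loc}$ normalized by $\int\kappa u^{\ps}dx=\int u^{\ps}dx$. For $k=1$ it gives $\mathrm d_1(u)\le C\|(\kappa-1)u^{\ps-1}\|_{(\ps)'}^{\vartheta}$, where $C$ and the small exponent $\vartheta$ depend on $n$, $p$, $H$, and $\|\kappa\|_\infty$.

Two problems are posed in~\cite[Section~1.4]{acg}. The first, on solutions of possibly infinite energy, has since been solved; see Le~\cite{le} and the references there. The second asks for a quantitative estimate in the presence of bubbling, already for the Euclidean norm.

\subsection{Main results}
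Our first theorem gives the optimal rate for one bubble. For the Euclidean norm it is the result of~\cite{lz}.

\begin{theorem}\label{th:one}
Let $1<p<n$, and let $u\in\Dp$ be non-negative and satisfy~\eqref{eq:energy} with $k=1$. Then there is a bubble $U_1$ such that
\[
\|\nabla(u-U_1)\|_p^{\max\{1,p-1\}}\le C\,\Gamma(u),
\]
where $C$ depends only on $n$, $p$, and $H$.
\end{theorem}

The main theorem solves the second problem of~\cite{acg}. The relative positions and scales of the bubbles are not restricted.

\begin{theorem}\label{th:multi}
Let $1<p<n$, and let $u\in\Dp$ be non-negative and satisfy~\eqref{eq:energy} with $k\ge2$. Then there are bubbles $U_1,\dots,U_k$ such that
\[
\Big\|\nabla\Big(u-\sum_{i=1}^kU_i\Big)\Big\|_p^p+\sum_{i\ne j}Q_{ij}\le C\,\Gamma(u),
\]
where $C$ depends only on $n$, $p$, $H$, and $k$.
\end{theorem}

If $p=2$ and $H^2$ is a quadratic form, then $\Delta_p^H$ is the Laplacian in suitable coordinates, and the optimal rates for $k\geq 2$ are those of~\cite{dsw,fg}. In all the other cases the exponent $1/p$ cannot be improved.

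\begin{theorem}\label{th:sharp}
Let $1<p<n$. If $k=1$, set $\theta=\max\{1,p-1\}$. If $k\ge2$, set $\theta=p$ and assume that $p\ne2$ or that $H^2$ is not a quadratic form. Then there are $c>0$ and positive functions $u_m\in\Dp$ satisfying~\eqref{eq:energy} such that
\[
0<\Gamma(u_m)\to0\qquad\text{and}\qquad \mathrm d_k(u_m)^\theta\ge c\,\Gamma(u_m).
\]
\end{theorem}

So, in contrast with the Laplacian, the optimal rate for a nonlinear operator does not depend on the dimension. The reason is that a sum of fundamental solutions is in general no longer a solution, so that a sum of distant bubbles has the wrong shape between its peaks.

By the Sobolev inequality, a solution of~\eqref{eq:kappa} satisfies $\Gamma(u)\le C\|(\kappa-1)u^{\ps-1}\|_{(\ps)'}$. Hence we obtain the following improvement of~\cite[Theorem~1.3]{acg}, in which $\kappa$ is merely measurable.

\begin{corollary}\label{cor}
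Let $u\in\Dp$ be a non-negative weak solution of~\eqref{eq:kappa} satisfying~\eqref{eq:energy}. Then
\[
\mathrm d_k(u)\le C(n,p,H,k)\,\big\|(\kappa-1)u^{\ps-1}\big\|_{(\ps)'}^{\vartheta},\qquad
\vartheta=\begin{cases}\min\{1,\frac1{p-1}\}&\text{if }k=1,\\ \frac1p&\text{if }k\ge2.\end{cases}
\]
\end{corollary}

The proofs for $p=2$ linearize the equation at the sum of the bubbles. Instead, we compare $u$ with one bubble $U$ at a time, through the quotient $\psi=u/U-1$ truncated at a small fixed level $\eta$. The other bubbles are then seen only through a non-negative flux $q$ across the truncation level. A spectral gap bounds the energy of the truncated quotient by $C\eta q$, up to terms in $\Gamma$. Testing the equation with the generator of dilations bounds $q$ by this energy, by $\Gamma$, and by the flux due to more concentrated bubbles. For small $\eta$ the two estimates close, and an induction on the scales concludes the proof.

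Several ingredients come from earlier work. Testing with the generator of dilations, and inducting from the most concentrated bubble, is how interactions are estimated in~\cite{dsw,fg}. The passage from a linear to a nonlinear spectral gap by compactness is due to Figalli \& Zhang~\cite{fz}; see also~\cite{lz}, and~\cite{yz} for a version which, like ours, uses the exact monotonicity remainder. For $p<2$ we estimate truncations at all levels, as Boccardo \& Gallou\"et~\cite{bg} do for equations with measure data.

\subsection{Open problems}
Our constants are obtained by compactness, and it would be interesting to make them explicit. Also, Theorem~\ref{th:sharp} concerns $\Gamma$. We do not know whether, for $k=1$ and $p>2$, the exponent in Corollary~\ref{cor} improves if the constant may depend on $\|\kappa\|_\infty$.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} contains the notation and some weighted inequalities, and Section~\ref{sec:gap} the spectral gap. The estimates for the truncated quotient, which are the core of the paper, are in Section~\ref{sec:quot}. Section~\ref{sec:inter} deals with pairs of bubbles. Theorems~\ref{th:one} and~\ref{th:multi} are proved in Section~\ref{sec:stab}, and Theorem~\ref{th:sharp} in Section~\ref{sec:sharp}.

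\section{Symmetries and preliminary results}\label{sec:prelim}

\subsection{Notation and symmetries}
A prime on an exponent denotes its H\"older conjugate. We set
\[
\alpha\coloneqq\frac{n-p}{p-1},\qquad\beta\coloneqq\frac{n-p}p,\qquad\Lambda\coloneqq\ps-p=\frac p\beta,\qquad\bar p\coloneqq\max\{2,p\},
\]
and note that $(\alpha+1)(p-1)=n-1$, $(\alpha+1)p=n+\alpha$, and $\alpha(\ps-1)=n+p'$. The truncation at level $s$ is $T_s(\tau)\coloneqq\max\{-s,\min\{\tau,s\}\}$. Unless otherwise stated, integrals are over $\R^n$ and the constants $c,C>0$ depend only on $n$, $p$, $H$, and $k$. We write $f\simeq g$ for $cg\le f\le Cg$.

The maps $u\mapsto\lambda^\beta u(\lambda\,\cdot+z)$ preserve $\|\nabla u\|_p$, $\|u\|_{\ps}$, $\Gamma(u)$, the family of bubbles, and their interactions. To work \emph{in the frame of} a bubble means to apply the map which sends it to
\[
U\coloneqq U[0,1].
\]
We write $r=H_0(x)$ and $d\mu\coloneqq U^{\ps}dx$. From~\eqref{eq:bubble},
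\begin{equation}\label{eq:size}
U[z,\lambda]\simeq\frac{\lambda^{\alpha/p}}{(\lambda+|x-z|)^\alpha},\qquad|\nabla U[z,\lambda]|\le\frac{C\,U[z,\lambda]}{\lambda+|x-z|},\qquad H^p(\nabla U)=\frac\alpha n\,r^{p'}U^{\ps}.
\end{equation}
The gradient bound is two-sided where $|x-z|\ge\lambda$. If $(z,\lambda)$ leaves every compact subset of $\R^n\times(0,\infty)$, then $U[z,\lambda]\to0$ weakly in $L^{\ps}$ and strongly in $L^1_{\rm loc}$.

Up to constant factors, the derivatives of $\log U[z,\lambda]$ in the parameters at $(0,1)$ are
\[
\zeta_0\coloneqq1-\frac p{1+r^{p'}},\qquad\zeta_l\coloneqq\frac{\partial_lU}U\quad(l=1,\dots,n).
\]
These functions are bounded and linearly independent, and $U\nabla\zeta_0=\beta^{-1}(\zeta_0-1)\nabla U$.

For $x\neq 0$ let $A\coloneqq Da(\nabla U)$. This matrix is symmetric, and $A\nabla U=(p-1)a(\nabla U)$ by homogeneity. If $g$ is bounded and $U\nabla g\in L^p$, then testing the equation of $U$ with $(\zeta_0-1)Ug$ and using~\eqref{eq:size} gives
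\begin{equation}\label{eq:eigen}
\begin{split}
\int U^2\la A\nabla g,\nabla\zeta_0\ra\,dx&=\frac{p-1}\beta\int(\zeta_0-1)U\la a(\nabla U),\nabla g\ra\,dx\\
&=\frac{p-1}\beta\int(\zeta_0-1)\Big(1-\frac{r^{p'}}{p-1}\Big)g\,d\mu=\Lambda\int g\,\zeta_0\,d\mu .
\end{split}
\end{equation}

\subsection{Pointwise inequalities}
For $X,Y\in\R^n$ with $X\ne0$, let
\[
N(X,Y)\coloneqq(|X|+|Y|)^{p-2}|Y|^2 .
\]
The quotient $N(X,Y)/|Y|$ increases with $|Y|$, and $N(X,Y_1+Y_2)\le CN(X,Y_1)+CN(X,Y_2)$. By~\eqref{eq:ell} and homogeneity, $Da(\xi)\simeq|\xi|^{p-2}\mathrm{Id}$ and $|D^2a(\xi)|\le C|\xi|^{p-3}$. Integrating along a segment gives the standard estimate
\begin{equation}\label{eq:mono}
\la a(X+Y)-a(X),Y\ra\simeq N(X,Y).
\end{equation}
We also have, for $|\tau|\le1$ and $\varepsilon>0$,
\begin{gather}
|X|\,\big|a(X+Y)-a(X)-Da(X)Y\big|\le CN(X,Y),\label{eq:taylor}\\
|\tau||X|^{p-1}|Y|\le\varepsilon\tau^2|X|^p+C_\varepsilon N(X,Y).\label{eq:young}
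\end{gather}
For $|Y|\le|X|/2$ these follow from Taylor's formula and Young's inequality. For $|Y|>|X|/2$ both left-hand sides are at most $C|Y|^p\simeq N(X,Y)$. Finally,
\begin{equation}\label{eq:Yp}
|Y|^p\le Cs^{p-\bar p}N(X,Y)+s^p|X|^p\quad\text{for }0<s\le1 .
\end{equation}
Indeed, $|Y|^p\le N(X,Y)$ if $p\ge2$, while $|Y|^p\le(2/s)^{2-p}N(X,Y)$ if $p<2$ and $|Y|\ge s|X|$.

For a vector field $Y\in L^p$ we set $\cN[Y]\coloneqq\int N(\nabla U,Y)\,dx$. Then
\begin{equation}\label{eq:norm}
\|Y\|_p\le C\cN[Y]^{1/p}+C\cN[Y]^{1/\bar p},\qquad \Gamma\|Y\|_p\le\varepsilon\cN[Y]+C_\varepsilon\Gamma^{\bar p'}\quad\text{for }\Gamma\in[0,1].
\end{equation}
The first bound is clear for $p\ge2$. For $p<2$ it follows from~\eqref{eq:Yp} with $s=\min\{1,\cN[Y]^{1/2}\}$. The second follows from the first by Young's inequality.

\subsection{Weighted inequalities}
We call $\varphi$ \emph{admissible} if $|\varphi|\le1$ and $U\varphi\in\Dp$. In this case $U\nabla\varphi\in L^p$, and we set
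\[
\cE[\varphi]\coloneqq\cN[U\nabla\varphi]+\int\varphi^2\,d\mu .
\]

\begin{lemma}\label{lem:weighted}
For every admissible $\varphi$ and every $\phi\in\Dp$,
\begin{gather}
\int\varphi^2|\nabla U|^p\,dx\le C\cE[\varphi],\label{eq:hardy}\\
\Big(\int|\varphi|^{2n'}d\mu\Big)^{1/n'}\le C\cE[\varphi],\label{eq:sob}\\
\cE[T_1(\phi/U)]\le C\cN[\nabla\phi].\label{eq:hardy2}
\end{gather}
\end{lemma}

\begin{proof}
Let $Y=U\nabla\varphi$. Testing the equation of $U$ with $U\varphi^2$ gives
\[
\int\varphi^2H^p(\nabla U)\,dx=\int\varphi^2\,d\mu-2\int\varphi\la a(\nabla U),Y\ra\,dx,
\]
and~\eqref{eq:hardy} follows from~\eqref{eq:young}.

Next let $w=(1+|x|)^{1-n}U\in L^{n'}$. By~\eqref{eq:size}, we have $U^{\ps}\le Cw^{n'}$ and $|\nabla w|\le C(U^{\ps}+|\nabla U|^p)$. The $L^1$ Sobolev inequality and~\eqref{eq:hardy} give
\[
\|\varphi^2w\|_{n'}\le C\cE[\varphi]+C\int|\varphi||Y|(1+|x|)^{1-n}\,dx .
\]
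Let $\varrho\in(0,1)$. Outside $B_\varrho$ we have $(1+|x|)^{1-n}\le C_\varrho|\nabla U|^{p-1}$, so this region contributes at most $C_\varrho\cE[\varphi]$, by~\eqref{eq:young} and~\eqref{eq:hardy}. In $B_1$ we have
\[
|\varphi||Y|\le CN(\nabla U,Y)+C\varphi^2|x|^{-b},\qquad b\coloneqq\frac{(p-2)_+}{p-1}<1 .
\]
This holds because there $N(\nabla U,Y)\ge c|x|^b|Y|^2$ if $p\ge2$, and $N(\nabla U,Y)\ge c\min\{|Y|^2,|Y|\}$ if $p<2$. By H\"older's inequality, $\int_{B_\varrho}\varphi^2|x|^{-b}dx\le C\varrho^{1-b}\|\varphi^2w\|_{n'}$. For small $\varrho$ this term is absorbed, and~\eqref{eq:sob} follows.

Finally, let $\varphi=T_1(\phi/U)$ and $F(\tau)=2\int_0^\tau T_1$. The function $UF(\phi/U)$ lies in $\Dp$ and has gradient $2\varphi\nabla\phi-\varphi^2\nabla U$. Using it as a test function, we get
\[
\int F(\phi/U)\,d\mu+\int\varphi^2H^p(\nabla U)\,dx=2\int\varphi\la a(\nabla U),\nabla\phi\ra\,dx .
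\]
By~\eqref{eq:young}, the left-hand side is at most $C\cN[\nabla\phi]$. Since $F(\phi/U)\ge\varphi^2$ and $U|\nabla\varphi|\le|\nabla\phi|+|\varphi||\nabla U|$, this proves~\eqref{eq:hardy2}.
\end{proof}

\section{Anisotropic spectral gap}\label{sec:gap}

In the Euclidean case the non-degeneracy of the bubbles is proved with spherical harmonics~\cite{fn,fz,pv}. We replace them with a theorem of Hilbert on convex bodies.

Let $\Sigma=\{H_0=1\}$ and write $x=r\theta$ with $\theta\in\Sigma$, so that $dx=r^{n-1}dr\,d\sigma(\theta)$ for the cone measure $\sigma$. For a function $\omega$ on $\Sigma$, set
\[
|\nabla\omega|_\Sigma^2\coloneqq\la\nabla^2H(\nabla H_0)\nabla\omega,\nabla\omega\ra .
\]
Since $\nabla^2H(\xi)\xi=0$, this does not depend on how $\omega$ is extended. Hilbert's theorem states that, for $\omega\in W^{1,2}(\Sigma)$ with $\int_\Sigma\omega\,d\sigma=0$,
\begin{equation}\label{eq:hilbert}
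\int_\Sigma|\nabla\omega|^2_\Sigma\,d\sigma\ge(n-1)\int_\Sigma\omega^2\,d\sigma,
\end{equation}
with equality exactly when $\omega=\la v,\nabla H_0\ra$ for some $v\in\R^n$. This is the description of the first non-zero eigenvalue of the Hilbert--Brunn--Minkowski operator, and of its eigenspace, in Kolesnikov \& Milman~\cite[Section~5.1]{km}. We apply it to the $C^2_+$ body $\{H_0\le1\}$, whose support function is $H$, and pull it back to $\Sigma$ by the Gauss map.

\begin{lemma}\label{lem:linear}
Let $g\in W^{1,2}_{\rm loc}(\R^n\setminus\{0\})\cap L^2(\mu)$ satisfy $\int g\,d\mu=0$ and
\[
\mathcal B[g]\coloneqq\int U^2\la A\nabla g,\nabla g\ra\,dx\le\Lambda\int g^2\,d\mu .
\]
Then $g$ is a linear combination of $\zeta_0,\dots,\zeta_n$.
\end{lemma}

\begin{proof}
We regard $U$ and $\zeta_0$ as functions of $r$, and set $w_0=r^{n-1}U^{\ps}$ and $w_1=(p-1)r^{n-1}U^2|U'|^{p-2}$. We have $Da=H^{p-2}[(p-1)\nabla H\otimes\nabla H+H\nabla^2H]$, together with $H(\nabla H_0)=1$ and $\nabla H(\nabla H_0(x))=\theta$. Hence
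\[
\mathcal B[g]=\int_0^\infty\!\!\int_\Sigma w_1\Big((\partial_rg)^2+\frac{|\nabla_\theta g|_\Sigma^2}{(p-1)r^2}\Big)d\sigma\,dr .
\]
Write $g=g_0(r)+g_1(r,\theta)$, where $g_0(r)$ is the $\sigma$-average of $g(r,\cdot)$. This splitting is orthogonal both for $\mathcal B$ and in $L^2(\mu)$. It therefore suffices to prove $\mathcal B[g_j]\ge\Lambda\int g_j^2d\mu$ for $j=0,1$, and to identify the cases of equality.

The function $\zeta_0$ has $\zeta_0'>0$. By~\eqref{eq:eigen}, it satisfies $\int_0^\infty\zeta_0w_0=0$ and $(w_1\zeta_0')(\tau)=\Lambda\int_\tau^\infty\zeta_0w_0$. Let $I=\int_0^\infty w_0$. By the Cauchy--Schwarz inequality and Fubini's theorem,
\begin{align*}
I\int_0^\infty g_0^2w_0&=\iint_{r<s}\big(g_0(s)-g_0(r)\big)^2w_0(r)w_0(s)\,dr\,ds\\
&\le\iint_{r<s}\big(\zeta_0(s)-\zeta_0(r)\big)\Big(\int_r^s\frac{(g_0')^2}{\zeta_0'}\Big)w_0(r)w_0(s)\,dr\,ds=\frac I\Lambda\int_0^\infty w_1(g_0')^2 .
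\end{align*}
Equality forces $g_0'/\zeta_0'$ to be constant, and then $g_0$ is a multiple of $\zeta_0$.

Differentiating the radial form of~\eqref{eq:crit} shows that $y=-U'/U>0$ solves
\[
-(w_1y')'+\frac{n-1}{p-1}\,\frac{w_1}{r^2}\,y=\Lambda w_0y\quad\text{in }(0,\infty).
\]
Let $f$ be such that $w_1(f')^2$, $w_1f^2/r^2$, and $w_0f^2$ are integrable. Then
\[
\int_0^\infty w_1\Big((f')^2+\frac{n-1}{p-1}\frac{f^2}{r^2}\Big)-\Lambda\int_0^\infty w_0f^2\ge\int_0^\infty w_1y^2\big((f/y)'\big)^2 .
\]
For compactly supported $f$ this is an identity, obtained by testing with $f^2/y$. The general case follows from Fatou's lemma, using cut-off functions with derivative $O(1/r)$. By~\eqref{eq:hilbert}, we may take $f=g_1(\cdot,\theta)$ for a.e.\ $\theta$, and we obtain $\mathcal B[g_1]\ge\Lambda\int g_1^2d\mu$. Equality forces $g_1=y(r)\omega(\theta)$ with $\omega$ extremal in~\eqref{eq:hilbert}. This means that $g_1=-\la v,\nabla U\ra/U$.
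\end{proof}

For a function $\varphi$ we define the energy density
\[
e[\varphi]\coloneqq\big\la a\big((1+\varphi)\nabla U+U\nabla\varphi\big)-a\big((1+\varphi)\nabla U\big),U\nabla\varphi\big\ra\geq 0 .
\]
By~\eqref{eq:mono}, we have $e[\varphi]\simeq N(\nabla U,U\nabla\varphi)$ where $|\varphi|\le\frac12$.

\begin{proposition}\label{prop:gap}
There are $\eta_0\in(0,\frac14]$ and $c_0>0$ such that every admissible $\varphi$ with $|\varphi|\le\eta_0$ satisfies
\[
c_0\,\cE[\varphi]\le\int e[\varphi]\,dx-\Lambda\int\varphi^2d\mu+\frac1{c_0}\Big(\int\varphi\,d\mu\Big)^2+\frac1{c_0}\sum_{l=0}^n\Big(\int\varphi\,\zeta_l\,d\mu\Big)^2 .
\]
\end{proposition}

\begin{proof}
Suppose that $\varphi_m$ violates the inequality with $\eta_0=c_0=1/m$. Let $\varepsilon_m=\|\varphi_m\|_{L^2(\mu)}$ and $g_m=\varphi_m/\varepsilon_m$. Then $0<\varepsilon_m\to0$ and, for large $m$,
\[
\cE[\varphi_m]\le C\varepsilon_m^2,\qquad\int e[\varphi_m]\,dx\le(\Lambda+o(1))\varepsilon_m^2,\qquad\int g_m\,d\mu\to0,\qquad\int g_m\zeta_l\,d\mu\to0 .
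\]
By~\eqref{eq:sob}, the sequence $g_m$ is bounded in $L^{2n'}(\mu)$.

Let $K$ be a closed annulus in $\R^n\setminus\{0\}$, and let $K_m=K\cap\{|\nabla\varphi_m|\le\sqrt{\varepsilon_m}\}$. The density $N(\nabla U,U\nabla\varphi_m)$ is at least $c_K|\nabla\varphi_m|^2$ on $K_m$, and at least $c_K\sqrt{\varepsilon_m}\,|\nabla\varphi_m|$ on $K\setminus K_m$. Hence $\mathbf 1_{K_m}\nabla g_m$ is bounded in $L^2(K)$, while $\mathbf 1_{K\setminus K_m}\nabla g_m\to0$ in $L^1(K)$.

By Rellich's theorem, a subsequence of $g_m$ converges a.e.\ to some $g$. The convergence holds in $L^2(\mu)$, because $\mu$ is finite and $n'>1$. Moreover, $\mathbf 1_{K_m}\nabla g_m\rightharpoonup\nabla g$ in $L^2(K)$. On $K_m$ we have, uniformly,
\[
e[\varphi_m]=(1+o(1))\,\varepsilon_m^2\,U^2\la A\nabla g_m,\nabla g_m\ra .
\]
Lower semicontinuity, followed by an exhaustion of $\R^n\setminus\{0\}$, gives $\mathcal B[g]\le\Lambda$. But $g$ has unit norm in $L^2(\mu)$ and is orthogonal to $1,\zeta_0,\dots,\zeta_n$. This contradicts Lemma~\ref{lem:linear}.
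\end{proof}

\section{Integral inequalities involving the quotient $u/U$}\label{sec:quot}

\subsection{Introduction of the quotient and the basic identity}
Given a non-negative $u\in\Dp$, we write $\Gamma=\Gamma(u)$ and
\[
t\coloneqq\frac uU,\qquad\psi\coloneqq t-1,\qquad\psi_s\coloneqq T_s(\psi),\qquad Y\coloneqq U\nabla\psi=\nabla u-t\nabla U,\qquad e\coloneqq e[\psi].
\]
The field $Y$ belongs to $L^p(\{|\psi|\le1\})$, so $\psi_s$ is admissible for $s\le1$. We set $E(s)\coloneqq\cE[\psi_s]$. By~\eqref{eq:hardy} and~\eqref{eq:sob},
\begin{equation}\label{eq:cheb}
\int_{\{|\psi|\ge s\}}|\nabla U|^p\,dx\le C\,\frac{E(s)}{s^2},\qquad\mu(\{|\psi|\ge s\})\le C\Big(\frac{E(s)}{s^2}\Big)^{n'}.
\end{equation}

\begin{lemma}\label{lem:ident}
Let $h$ be Lipschitz, piecewise $C^1$, and zero outside $[-\frac12,\frac12]$. Set $G(\tau)=\int_0^\tau h(s)(1+s)^{p-2}ds$. Let $(\zeta,\Lambda_\zeta)$ be either $(1,0)$ or $(\zeta_0,\Lambda)$. Then
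\begin{multline*}
\left|\int\zeta h'(\psi)\,e\,dx-\int\zeta\Big[(t^{\ps-1}-t^{p-1})h(\psi)-\Lambda_\zeta G(\psi)\Big]d\mu\right|\\
\le C\int|h(\psi)|\,e\,dx+\Gamma\,\|\nabla(U\zeta h(\psi))\|_p ,
\end{multline*}
with $C$ independent of $h$.
\end{lemma}

\begin{proof}
We test with $\phi=U\zeta h(\psi)\in\Dp$. Let $b=a(\nabla u)-t^{p-1}a(\nabla U)$, so that $\la b,Y\ra=e$. Then
\[
\la a(\nabla u),\nabla\phi\ra=t^{p-1}\la a(\nabla U),\nabla\phi\ra+\zeta h'(\psi)\,e+h(\psi)\la b,\zeta\nabla U+U\nabla\zeta\ra .
\]
Since $|\zeta\nabla U+U\nabla\zeta|\le C|\nabla U|$, estimate~\eqref{eq:taylor} allows us to replace $b$ by $t^{p-2}AY$ in the last term, with an error at most $C|h(\psi)|e$. That term then becomes
\[
\phi\,\la a(\nabla U),\nabla t^{p-1}\ra+U^2\la A\nabla G(\psi),\nabla\zeta\ra .
\]
The equation of $U$ gives $\int\la a(\nabla U),\nabla(t^{p-1}\phi)\ra\,dx=\int\zeta t^{p-1}h(\psi)\,d\mu$. By~\eqref{eq:eigen}, the term containing $G$ integrates to $\Lambda_\zeta\int\zeta G(\psi)\,d\mu$. Finally, $\int u^{\ps-1}\phi\,dx=\int\zeta t^{\ps-1}h(\psi)\,d\mu$. The claim now follows from the definition of $\Gamma$.
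\end{proof}

\subsection{Estimates for the truncated quotient}
Given $\eta\in(0,\frac14]$, consider a sequence of non-negative functions $u=u_m\in\Dp$ such that
\begin{gather}
\Gamma\to0,\qquad u\to U\ \text{ in }L^1_{\rm loc},\qquad\int_{\{u\le2U\}}|\nabla(u-U)|^p\,dx\to0,\label{eq:H1}\\
\int\psi_\eta\,\zeta_l\,d\mu=0\quad\text{for }l=0,\dots,n.\label{eq:H2}
\end{gather}
These conditions allow $u$ to contain further bubbles. We omit the index $m$, and $o(X)$ stands for a quantity bounded by $\varepsilon_mX$ with $\varepsilon_m\to0$. We set
\[
E\coloneqq E(2\eta),\qquad\phi^+\coloneqq\big(u-(1+\eta)U\big)_+,\qquad\phi^-\coloneqq\big((1-\eta)U-u\big)_+ .
\]

\begin{proposition}\label{prop:key}
There are $\eta\in(0,\frac14]$, $L\ge1$, and $C$, depending only on $n$, $p$, and $H$, with the following property. If~\eqref{eq:H1} and~\eqref{eq:H2} hold, then $E\to0$ and, for large $m$,
\begin{gather}
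\int_{\{|\psi|\ge\eta\}}|\nabla U|^p\,dx\le CE,\qquad\mu(\{|\psi|\ge\eta\})=o(E),\label{eq:K1}\\
\|\nabla\phi^-\|_p^p=o(E+\Gamma),\label{eq:K2}\\
E+\cN[\nabla\phi^-]\le C\cN[\nabla\phi^+]+C\Gamma^{\bar p'},\label{eq:K3}\\
E\le C\Gamma+C\int_{B_{2L}\cap\{\psi>\eta\}}\big(u^{\ps-1}+|\nabla u|^{p-1}\big)\,dx,\label{eq:K4}\\
\int_{\{\psi\le\eta\}}|\nabla(u-U)|^p\,dx\le C(E+\Gamma).\label{eq:K5}
\end{gather}
\end{proposition}

\begin{proof}
We have $Y=\nabla(u-U)-\psi\nabla U$. By~\eqref{eq:H1} and dominated convergence,
\begin{equation}\label{eq:Ysmall}
\|Y\mathbf 1_{\{|\psi|\le2\eta\}}\|_p\to0\qquad\text{and}\qquad E\to0 .
\end{equation}
Thus~\eqref{eq:K1} follows from~\eqref{eq:cheb}, for any fixed $\eta$. We introduce the fluxes
\[
q_\pm\coloneqq\frac1\eta\int_{\{\eta<\pm\psi<2\eta\}}e\,dx,\qquad q\coloneqq q_++q_- .
\]
Since $|\psi_{2\eta}|\le2|\psi_\eta|$, they satisfy
\begin{equation}\label{eq:Eq}
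\eta q\le CE,\qquad E\le4E(\eta)+C\eta q .
\end{equation}
From~\eqref{eq:Eq} until $\eta$ is fixed at the end of Step~3, \emph{the constants $C$ do not depend on $\eta$}. The terms $o(\cdot)$ and the threshold for $m$ may depend on it.

\smallskip
\noindent\emph{Step 1. The lower truncation.}
We test the equations of $u$ and $U$ with $\phi^-\le U$. By~\eqref{eq:mono},
\[
c\,\cN[\nabla\phi^-]\le\int\big\la a((1-\eta)\nabla U)-a(\nabla u),\nabla\phi^-\big\ra\,dx\le\mu(\{\psi<-\eta\})+\Gamma\|\nabla\phi^-\|_p .
\]
Using~\eqref{eq:norm} and~\eqref{eq:K1} for the first estimate below, and~\eqref{eq:hardy2} for the second, we get
\begin{equation}\label{eq:minus}
\cN[\nabla\phi^-]\le o(E)+C\Gamma^{\bar p'},\qquad\eta q_\pm\le C\cN[\nabla\phi^\pm].
\end{equation}
By~\eqref{eq:Yp} and~\eqref{eq:cheb}, we have $\|\nabla\phi^-\|_p^p\le s^{p-\bar p}\,o(E+\Gamma)+Cs^p\eta^{-2}E$ for each $s\in(0,1]$. This proves~\eqref{eq:K2}.

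\smallskip
\noindent\emph{Step 2. The flux controls the energy.}
Let $\chi$ be equal to $1$ on $[-\eta,\eta]$, to $0$ outside $[-2\eta,2\eta]$, and affine in between. By~\eqref{eq:Ysmall}, we have $\|\nabla(U\zeta\chi(\psi))\|_p\le C$ for $\zeta\in\{1,\zeta_0\}$ and large $m$. Also,
\[
\big|(t^{\ps-1}-t^{p-1})\chi(\psi)-\Lambda\psi_\eta\big|\le C\psi_\eta^2+C\mathbf 1_{\{|\psi|\ge\eta\}} .
\]
Lemma~\ref{lem:ident} with $h=\chi$ and $\zeta=1$ therefore yields
\begin{equation}\label{eq:mean}
\Big|\int\psi_\eta\,d\mu\Big|\le C(q+E+\Gamma).
\end{equation}

For $0<s\le\eta$, let $h_s=\chi T_s$ and
\[
\tau(s)\coloneqq\int|\psi_{2\eta}-\psi_s|\,d\mu=\int_s^{2\eta}\mu(\{|\psi|>s'\})\,ds' .
\]
Then $\int h_s'(\psi)e\,dx=\int e[\psi_s]\,dx-sq$, and
\[
(t^{\ps-1}-t^{p-1})h_s(\psi)\le(\Lambda+C\eta)\psi_{2\eta}\psi_s=(\Lambda+C\eta)\big(\psi_s^2+s|\psi_{2\eta}-\psi_s|\big).
\]
Lemma~\ref{lem:ident} with $h=h_s$ and $\zeta=1$ gives
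\[
\int e[\psi_s]\,dx-\Lambda\int\psi_s^2\,d\mu\le C\eta E(s)+Cs\big(q+E+\tau(s)\big)+\Gamma\|\nabla(Uh_s(\psi))\|_p .
\]
We apply Proposition~\ref{prop:gap} to $\psi_s$. Its last two terms are estimated by~\eqref{eq:H2}, \eqref{eq:mean}, and the bound $\int|\psi_\eta-\psi_s|\,d\mu\le\tau(s)$. If $\eta\le\eta_0$ is small enough to absorb $C\eta E(s)$, we obtain, for all $s\in(0,\eta]$,
\begin{equation}\label{eq:Es}
E(s)\le Cs\big(q+E+\tau(s)\big)+C\big(q+E+\Gamma+\tau(s)\big)^2+C\Gamma\|\nabla(Uh_s(\psi))\|_p .
\end{equation}

Take $s=\eta$. We have $\tau(\eta)=o(E)$ by~\eqref{eq:K1}, and $(q+E)^2=o(E)$ by~\eqref{eq:Eq}. Since $|h_\eta'|\le1$ and $|h_\eta(\psi)|\le|\psi_{2\eta}|$, estimate~\eqref{eq:hardy} gives $\cN[\nabla(Uh_\eta(\psi))]\le CE$. So, by~\eqref{eq:norm}, the last term in~\eqref{eq:Es} is at most $E/16+C\Gamma^{\bar p'}$. Together with~\eqref{eq:Eq}, this gives
\[
E\le C\eta q+\big(\tfrac14+C\eta+o(1)\big)E+C\Gamma^{\bar p'}.
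\]
We estimate $\eta q_-$ by~\eqref{eq:minus}. For small $\eta$ we arrive at
\begin{equation}\label{eq:Eflux}
E\le C\eta\,q_++C\Gamma^{\bar p'}.
\end{equation}
Now~\eqref{eq:K3} follows from~\eqref{eq:minus} and~\eqref{eq:Eflux}.

\smallskip
\noindent\emph{Step 3. Testing with the generator of dilations.}
We use Lemma~\ref{lem:ident} with $h=\chi$ and $\zeta=\zeta_0$. Where $|\psi|\le\eta$, the expression in square brackets is
\[
t^{\ps-1}-t^{p-1}-\Lambda\,\frac{t^{p-1}-1}{p-1}=O(\psi^2),
\]
because the linear terms cancel. Elsewhere it is bounded. By~\eqref{eq:K1}, it follows that
\[
\frac1\eta\int_{\{\eta<\psi<2\eta\}}\zeta_0\,e\,dx\le C(q_-+E+\Gamma).
\]
Choose $L\ge1$ so that $\zeta_0\ge\frac12$ outside $B_L$. Since $e\geq 0$ and $\zeta_0$ is bounded, we deduce
\[
q_+\le C(q_0+q_-+E+\Gamma),\qquad\text{where}\quad q_0\coloneqq\frac1\eta\int_{B_L\cap\{\eta<\psi<2\eta\}}e\,dx .
\]
We insert this in~\eqref{eq:Eflux} and use~\eqref{eq:minus} again. This gives $E\le C(q_0+\Gamma)+(C\eta+o(1))E$. We now fix $\eta$ so small that the last term can be absorbed. Then
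\begin{equation}\label{eq:Eq0}
E\le C(q_0+\Gamma).
\end{equation}

\smallskip
\noindent\emph{Step 4. The flux inside $B_L$.}
Let $\xi\in C_c^\infty(B_{2L})$ be non-negative and equal to $1$ on $B_L$. Let $h(s)=\min\{1,(s-\eta)_+/\eta\}$ and $F(s)=\int_0^sh'(s')(1+s')^{p-1}ds'$. Both functions are bounded and vanish for $s\le\eta$. The test function $\phi=\xi Uh(\psi)$ has $\|\nabla\phi\|_p\le C$, and
\[
\la a(\nabla u),\nabla\phi\ra=\xi h'(\psi)\,e+\xi U\la a(\nabla U),\nabla F(\psi)\ra+h(\psi)\la a(\nabla u),\nabla(\xi U)\ra .
\]
We integrate the middle term by parts, noting that $\diver(\xi Ua(\nabla U))$ is bounded. This gives
\[
q_0\le C\Gamma+C\int_{B_{2L}\cap\{\psi>\eta\}}\big(1+u^{\ps-1}+|\nabla u|^{p-1}\big)\,dx .
\]
On the domain of integration $u\ge U\ge c$. Hence~\eqref{eq:K4} follows from~\eqref{eq:Eq0}.

\smallskip
\noindent\emph{Step 5. The gradient estimate.}
On $\{\psi<-\eta\}$ we have $\nabla(u-U)=-\nabla\phi^--\eta\nabla U$, which is controlled by~\eqref{eq:K1} and~\eqref{eq:K2}. On $\{|\psi|\le\eta\}$ we use $\nabla(u-U)=Y+\psi\nabla U$. If $p\ge2$, then $|Y|^p\le N(\nabla U,Y)$ and $|\psi|^p\le\psi^2$ there, so~\eqref{eq:K5} follows from~\eqref{eq:hardy}.

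Let $p<2$ and $\delta\coloneqq E+\Gamma$. We may assume $\delta>0$, since otherwise $u=U$. We claim that, for a constant $K\ge3$,
\begin{equation}\label{eq:linear-growth}
E(s)\le Cs\delta\quad\text{for }K\delta\le s\le\eta .
\end{equation}
By~\eqref{eq:Ysmall}, we have $\|\nabla(Uh_s(\psi))\|_p\le Cs+\|U\nabla\psi_s\|_p$. Hence~\eqref{eq:Es}, \eqref{eq:Eq}, and~\eqref{eq:norm} give
\[
E(s)\le C\big(s\,y(s)+y(s)^2\big),\qquad y(s)\coloneqq\delta+\tau(s).
\]
The function $y$ is Lipschitz and non-increasing, and $y(\eta)\le2\delta$ for large $m$. At almost every $s$ with $y(s)\le s$, estimate~\eqref{eq:cheb} yields
\[
-y'(s)=\mu(\{|\psi|>s\})\le C\big(y(s)/s\big)^{n'},\qquad\text{that is,}\qquad (y^{1-n'})'(s)\le Cs^{-n'}.
\]
Suppose that $y(s_*)=3\delta$ for some $s_*\in[K\delta,\eta]$. Then $y(s)\le s$ on $[s_*,\eta]$, and integration gives
\[
(2\delta)^{1-n'}-(3\delta)^{1-n'}\le C(K\delta)^{1-n'}.
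\]
This is false if $K$ is large. Thus $y<3\delta$ on $[K\delta,\eta]$, which proves~\eqref{eq:linear-growth}.

Let $s_j=2^{-j}\eta$, and let $J$ be such that $K\delta\le s_J<2K\delta$. Set $S_j=\{s_{j+1}<|\psi|\le s_j\}$ for $j<J$, and $S_J=\{|\psi|\le s_J\}$. Then $\int_{S_j}|\nabla U|^pdx\le C\delta/s_j$. For $j<J$ this follows from~\eqref{eq:cheb} and~\eqref{eq:linear-growth}, and for $j=J$ from $s_J\simeq\delta$. By~\eqref{eq:Yp} with $s=s_j$,
\[
\int_{S_j}|\nabla(u-U)|^p\,dx\le Cs_j^{p-2}E(s_j)+Cs_j^p\int_{S_j}|\nabla U|^p\,dx\le Cs_j^{p-1}\delta .
\]
Since $p>1$, summing over $j$ proves~\eqref{eq:K5}.
\end{proof}

\section{Interaction estimates}\label{sec:inter}

The next lemma shows that $Q_{ij}$ is the size of the energy in the region where two bubbles meet.

\begin{lemma}\label{lem:pair}
Let $U_i,U_j$ be bubbles with $\lambda_j\le\lambda_i$. Then
\begin{equation}\label{eq:overlap}
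\int_{\{U_i/2\le U_j\le2U_i\}}\big(|\nabla U_i|^p+|\nabla U_j|^p\big)\,dx\le CQ_{ij}.
\end{equation}
Moreover, if $Q_{ij}$ is small enough, there is a ball $B$ such that
\begin{equation}\label{eq:ball}
U_i\ge4U_j\ \text{ in }B,\qquad|B|\inf_B|\nabla U_j|^p\ge cQ_{ij},\qquad|B|^{p/\ps}\inf_BU_i^p\ge cQ_{ij}.
\end{equation}
\end{lemma}

\begin{proof}
In the frame of $U_i$ we have $U_j=U[z,\lambda]$ with $\lambda\le1$. Set $d=1+|z|$ and $\ell=\lambda^{1/p}d\ge\lambda$. Then
\[
Q_{ij}=\lambda^\beta d^{-\alpha}=(\lambda/\ell)^\alpha=\ell^{n-p}d^{-\alpha p}.
\]
On the set in~\eqref{eq:overlap}, estimate~\eqref{eq:size} gives $\lambda+|x-z|\simeq\lambda^{1/p}(1+|x|)$. In particular $d\le1+|x|+|x-z|\le C(1+|x|)$, and so
\[
c\,\ell\le\lambda+|x-z|\le C(1+|x|).
\]
By~\eqref{eq:size} again, the integrand in~\eqref{eq:overlap} is at most $C\lambda^\alpha(\lambda+|x-z|)^{-n-\alpha}$. Its integral is thus at most $C(\lambda/\ell)^\alpha$.

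For~\eqref{eq:ball}, let $K\ge1$ and suppose first that $K\lambda^{1/p}\le1$. Let $B$ have radius $K\ell$ and center at distance $2K\ell$ from $z$. In $B$ we have $K\ell\le|x-z|\le3K\ell\le3d$. Hence $U_i\ge cd^{-\alpha}$ and $U_j\le CK^{-\alpha}d^{-\alpha}$ there, with constants independent of $K$. We fix $K$ so that $U_i\ge4U_j$ in $B$. As $|\nabla U_j|^p\ge c\lambda^\alpha\ell^{-n-\alpha}$ in $B$, all of~\eqref{eq:ball} follows.

If instead $K\lambda^{1/p}>1$, then $\lambda\simeq1$ and $Q_{ij}\simeq d^{-\alpha}$, so $d$ is large. Take $B=B_{\varepsilon d}(0)$ with $\varepsilon\le\frac14$. In $B$ we have $U_i\ge c(1+\varepsilon d)^{-\alpha}$, $U_j\le Cd^{-\alpha}$, and $|\nabla U_j|^p\ge cd^{-n-\alpha}$. We obtain~\eqref{eq:ball} by fixing $\varepsilon$ small and then taking $d\geq 1/\varepsilon$.
\end{proof}

\section{Anisotropic stability results}\label{sec:stab}

In this section we prove Theorems~\ref{th:one} and~\ref{th:multi}. The constants $\eta$ and $L$ are those of Proposition~\ref{prop:key}.

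\subsection*{Step 1. Reduction and choice of the bubbles}
Suppose that the theorem under consideration is false. Then for each $m$ there is a function $u=u_m$, satisfying its hypotheses, for which the left-hand side of the asserted inequality exceeds $m\Gamma(u)$ for every choice of bubbles. That left-hand side is bounded, so $\Gamma=\Gamma(u)\to0$. Along a subsequence, Theorem~A provides bubbles satisfying~\eqref{eq:struwe}. We shall modify them slightly and prove the inequality for large $m$ with a fixed constant, which is a contradiction.

Fix $i$ and work in the frame of $U_i$. By~\eqref{eq:struwe}, we have $u\to U$ in $L^1_{\rm loc}$. For $\pi=(z,\lambda)$ near $\pi_0=(0,1)$, define
\[
F_m(\pi)\coloneqq\int T_\eta\Big(\frac u{U[\pi]}-1\Big)\,\nabla_\pi\log U[\pi]\;U[\pi]^{\ps}dx\in\R^{n+1}.
\]
These maps are continuous. Near $\pi_0$ they converge uniformly to the map $F$ obtained by replacing $u$ with $U$. We have $F(\pi)=-\mathsf G(\pi-\pi_0)+o(|\pi-\pi_0|)$, where $\mathsf G$ is the Gram matrix in $L^2(\mu)$ of the components of $\nabla_\pi\log U[\pi_0]$. This matrix is positive definite. Thus, on any small sphere around $\pi_0$, we have $\la F_m(\pi),\pi-\pi_0\ra<0$ for large $m$. By Brouwer's theorem, $F_m$ has a zero $\pi_m$ with $\pi_m\to\pi_0$.

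We replace $U_i$ by the bubble corresponding to $\pi_m$, for each $i$. Then~\eqref{eq:struwe} still holds, and~\eqref{eq:H2} holds in the frame of each $U_i$.

Condition~\eqref{eq:H1} holds in each frame too. By~\eqref{eq:struwe}, it is enough to check that $\int_{\{u\le2U_i\}}|\nabla U_j|^pdx\to0$ for $j\ne i$. In the frame of $U_j$ we have $u\to U$ and $U_i\to0$ in $L^1_{\rm loc}$. Hence the indicator of $\{u\le2U_i\}$ tends to zero locally in measure, and dominated convergence applies.

We may therefore use Proposition~\ref{prop:key} in each frame. We denote the corresponding quantities by $\psi^i=u/U_i-1$, $\phi_i^\pm$, and $E_i$, and we set
\[
\rho\coloneqq u-\sum_{i=1}^kU_i,\qquad D\coloneqq\Gamma+\sum_{i=1}^kE_i\to0 .
\]
We label the bubbles so that $\lambda_1\le\dots\le\lambda_k$.

\subsection*{Step 2. Proof of Theorem~\ref{th:one}}
Let $k=1$ and work in the frame of $U_1$. Testing the equations of $u$ and $U$ with $\phi^+$ and using~\eqref{eq:mono} and~\eqref{eq:K1}, we find
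\[
c\,\cN[\nabla\phi^+]\le\int_{\{\psi>\eta\}}u^{\ps}dx+\Gamma\|\nabla\phi^+\|_p\le o(E)+C\|\phi^+\|_{\ps}^{\ps}+\Gamma\|\nabla\phi^+\|_p .
\]
Since $\|\phi^+\|_{\ps}\le\|\rho\|_{\ps}\to0$, the Sobolev inequality gives $\|\phi^+\|_{\ps}^{\ps}=o(\|\nabla\phi^+\|_p^p)$. By~\eqref{eq:Yp} and~\eqref{eq:K1}, we have $\|\nabla\phi^+\|_p^p\le C\cN[\nabla\phi^+]+CE$. Using~\eqref{eq:norm}, we get
\[
\cN[\nabla\phi^+]\le o(E)+C\Gamma^{\bar p'}.
\]
Together with~\eqref{eq:K3}, this gives $E+\cN[\nabla\phi^+]+\cN[\nabla\phi^-]\le C\Gamma^{\bar p'}$. As $\rho=U\psi_\eta+\phi^+-\phi^-$, estimate~\eqref{eq:hardy} yields $\cN[\nabla\rho]\le C\Gamma^{\bar p'}$. By~\eqref{eq:norm}, we conclude that $\|\nabla\rho\|_p\le C\Gamma^{1/(\bar p-1)}$. This proves Theorem~\ref{th:one}.

From now on, $k\ge2$.

\subsection*{Step 3. The energies control the interactions}
We claim that
\begin{equation}\label{eq:QE}
Q_{ij}\le CE_j+o(D)\quad\text{for }j<i .
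\end{equation}
Let $B$ be the ball in~\eqref{eq:ball}. At a point of $B$ where $u\ge U_i/2$, we have $\psi^j\ge1$. At the other points of $B$, we have $\phi_i^-\ge U_i/4$. One of these two sets has measure at least $|B|/2$. Hence
\[
cQ_{ij}\le\int_{\{\psi^j\ge\eta\}}|\nabla U_j|^p\,dx+\|\phi_i^-\|_{\ps}^p ,
\]
and~\eqref{eq:QE} follows from~\eqref{eq:K1}, \eqref{eq:K2}, and the Sobolev inequality.

\subsection*{Step 4. The energies control the distance}
We claim that
\begin{equation}\label{eq:rhoD}
\|\nabla\rho\|_p^p\le CD .
\end{equation}
Let $\mathcal G_i=\{|\psi^i|<\eta\}$. Since $\eta\le\frac14$, we have $U_i/2\le U_j\le2U_i$ on $\mathcal G_i\cap\mathcal G_j$. So~\eqref{eq:K1}, \eqref{eq:overlap}, and~\eqref{eq:QE} give
\[
\int_{\R^n\setminus\mathcal G_j}|\nabla U_j|^p\,dx+\int_{\mathcal G_i}|\nabla U_j|^p\,dx\le CD\quad\text{for }j\ne i .
\]
We combine this with~\eqref{eq:K5} and the bound $|\nabla\rho|\le|\nabla(u-U_i)|+\sum_{j\ne i}|\nabla U_j|$. It follows that the integral of $|\nabla\rho|^p$ is at most $CD$ over $\mathcal G_i$, and also over $\{\psi^i\le\eta\}\setminus\bigcup_j\mathcal G_j$.

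It remains to consider $\Omega=\bigcap_i\{\psi^i>\eta\}$. By~\eqref{eq:K1}, we have $\int_\Omega(|\nabla U_i|^p+U_i^{\ps})\,dx\le CD$ for every $i$. The function $\phi=(u-(1+\eta)\max_iU_i)_+$ is positive exactly on $\Omega$. Testing with it and using Young's inequality, we get
\[
\|\nabla\phi\|_p^p\le CD+C\|\phi\|_{\ps}^{\ps}+C\Gamma\|\nabla\phi\|_p .
\]
Moreover, $\|\phi\|_{\ps}\le\|\rho\|_{\ps}+\sum_i\|U_i\|_{L^{\ps}(\Omega)}\to0$, so the middle term is absorbed by the Sobolev inequality. Thus $\|\nabla\phi\|_p^p\le CD$. Since $|\nabla\rho|\le|\nabla\phi|+C\sum_i|\nabla U_i|$ in $\Omega$, the claim follows.

\subsection*{Step 5. Induction on the scales and conclusion}
Fix $i$, work in the frame of $U_i$, and let $\mathcal O=B_{2L}\cap\{\psi^i>\eta\}$. By~\eqref{eq:K1}, we have $|\mathcal O|=o(D)$. We estimate the integral in~\eqref{eq:K4} by splitting $u=\rho+\sum_jU_j$.

By H\"older's inequality and~\eqref{eq:rhoD},
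\[
\int_{\mathcal O}\big(|\rho|^{\ps-1}+|\nabla\rho|^{p-1}\big)\,dx\le CD^{1-1/\ps}|\mathcal O|^{1/\ps}+CD^{1-1/p}|\mathcal O|^{1/p}=o(D).
\]
If $j\ge i$, or if $j<i$ and $|z_j|\ge3L$, then $U_j+|\nabla U_j|\le C$ in $B_{2L}$ by~\eqref{eq:size}. Such a bubble contributes at most $C|\mathcal O|=o(D)$. If $j<i$ and $|z_j|<3L$, then $\int U_j^{\ps-1}dx=C\lambda_j^\beta$ and $|\nabla U_j|^{p-1}\le C\lambda_j^\beta|x-z_j|^{1-n}$. Such a bubble contributes at most $C\lambda_j^\beta\le CQ_{ij}$. With~\eqref{eq:QE}, we obtain
\[
E_i\le C\Gamma+C\sum_{j<i}Q_{ij}+o(D)\le C\Gamma+C\sum_{j<i}E_j+o(D).
\]
By induction on $i$, this gives $E_i\le C\Gamma+o(D)$ for all $i$. Therefore $D\le C\Gamma$ for large $m$. By~\eqref{eq:QE} and~\eqref{eq:rhoD},
\[
\|\nabla\rho\|_p^p+\sum_{i\ne j}Q_{ij}\le C\Gamma .
\]
This is the desired contradiction, and Theorem~\ref{th:multi} is proved. \qed

\section{Optimality of the exponents}\label{sec:sharp}

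In this section we prove Theorem~\ref{th:sharp}. The functions constructed below have $\mathrm d_k>0$, so they have $\Gamma>0$ by Theorems~\ref{th:one} and~\ref{th:multi}.

\subsection{One bubble}
The usual Euclidean examples work for any norm; compare~\cite{fz,lz}.

For $p\le2$, take $u=(1+\varepsilon)U$. Then $\Gamma(u)\le C\varepsilon$. All bubbles have the same gradient norm, so $\mathrm d_1(u)\ge\varepsilon\|\nabla U\|_p$.

For $p>2$, take $u=U+\varepsilon\varphi(\cdot-x_0)$, where $0\le\varphi\in C_c^\infty(B_1)$ and $\|\nabla\varphi\|_p=1$. If $\varepsilon$ is small and $|x_0|$ is large in terms of $\varepsilon$, then $\Gamma(u)\le C\varepsilon^{p-1}$. A bubble within distance $\varepsilon$ of $u$ is within distance $2\varepsilon$ of $U$, so its parameters lie in a fixed compact set. Its gradient is then uniformly small on $B_1(x_0)$ as $|x_0|\to\infty$. Hence $\mathrm d_1(u)\ge\varepsilon/2$ for large $|x_0|$.

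\subsection{Several bubbles}
Let $k\ge2$, and assume that $p\ne2$ or that $H^2$ is not a quadratic form. Let $\Phi\coloneqq H_0^{-\alpha}$. Then $a(\nabla\Phi)=-\alpha^{p-1}xH_0^{-n}$, so $\Phi$ is a multiple of the fundamental solution.

\begin{lemma}\label{lem:nonadd}
There are distinct points $y_1,\dots,y_k$ and numbers $c_1,\dots,c_k>0$ such that $\Psi\coloneqq\sum_ic_i\Phi(\cdot-y_i)$ is not a weak solution of $\Delta_p^H\Psi=0$ in $\R^n\setminus\{y_1,\dots,y_k\}$.
\end{lemma}

\begin{proof}
Suppose the contrary, and let $c_3,\dots,c_k\to0$. Then $\Phi+s\Phi(\cdot-y)$ is a solution outside $\{0,y\}$ for all $s>0$ and $y\ne0$. The flux of its stress field through a large sphere equals the sum of the fluxes through small spheres around the two poles. In the limit this gives $(1+s)^{p-1}=1+s^{p-1}$, and so $p=2$.

Let $M=Da(\nabla\Phi)$, which is $C^1$ away from the origin. We differentiate the equation at $s=0$ and evaluate it at a fixed $x_0\ne0$. With $w=x_0-y$, we get
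\[
\tr\big(M(x_0)\nabla^2\Phi(w)\big)+\la\diver M(x_0),\nabla\Phi(w)\ra=0\quad\text{for all }w\ne0,x_0 .
\]
The two terms have different homogeneities in $w$, so both vanish. Thus $\Phi(M(x_0)^{1/2}\,\cdot)$ is harmonic away from the origin and homogeneous of degree $2-n$. Such a function is constant on the unit sphere. Hence $H_0^2$, and with it $H^2$, is a quadratic form. This is a contradiction.
\end{proof}

We fix $y_i$ and $c_i$ as in Lemma~\ref{lem:nonadd}, and from now on constants may depend on them. Choose $\lambda_i$ so that $U[0,\lambda_i]/\Phi\to c_i$ at infinity. For large $R$, set
\[
U_i\coloneqq U[Ry_i,\lambda_i],\qquad r_i\coloneqq H_0(x-Ry_i),\qquad\mathcal U\coloneqq\sum_iU_i,\qquad v_0\coloneqq\max_iU_i .
\]
Let $\varrho\ge1$ be a radius, to be fixed independently of $R$, and define
\[
g(x,s)\coloneqq\begin{cases}v_0(x)^{\ps-1}&\text{if }\min_ir_i<\varrho,\\ s^{\ps-1}&\text{otherwise.}\end{cases}
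\]
Until $\varrho$ is fixed, the constants depend neither on $\varrho$ nor on $R$.

\smallskip
\noindent\emph{Step 1. Construction.}
Let $v_{l+1}\in\Dp$ solve $-\Delta_p^Hv_{l+1}=g(x,v_l)$. The function $g$ is non-decreasing in $s$, and $g(x,v_0)\ge U_i^{\ps-1}$ for each $i$. By the comparison principle, $v_0\le v_1\le v_2\le\dots$

We use the potential estimate of Kilpel\"ainen \& Mal\'y~\cite[Theorem~1.6]{kima}, with the radius sent to infinity. It states that a non-negative $v\in\Dp$ with $-\Delta_p^Hv=f\ge0$ satisfies
\[
v(x)\le C\int_0^\infty\Big(s^{p-n}\int_{B_s(x)}f\Big)^{\frac1{p-1}}\frac{ds}s .
\]
For $f=(1+|x|)^{-n-p'/2}$ the right-hand side is at most $C(1+|x|)^{-\alpha}$, as one sees by splitting the integral at $s=(1+|x|)/2$. Now, if $v_l\le K\mathcal U$, then
\[
g(x,v_l)\le C\big(1+K^{\ps-1}\varrho^{-p'/2}\big)\sum_i(1+r_i)^{-n-p'/2}.
\]
Hence $v_{l+1}\le C_0(1+K^{\ps-1}\varrho^{-p'/2})^{1/(p-1)}\mathcal U$ for some $C_0\ge1$. We fix $K=2^{1/(p-1)}C_0$ and require $\varrho^{p'/2}\ge K^{\ps-1}$. By induction, $v_l\le K\mathcal U$ for all $l$.

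The right-hand sides $g(x,v_l)$ therefore converge in $L^{(\ps)'}$. So $v_l$ converges in $\Dp$ to a function $u_R$ with
\[
-\Delta_p^Hu_R=g(x,u_R),\qquad v_0\le u_R\le K\mathcal U .
\]

\smallskip
\noindent\emph{Step 2. The residual.}
Fix $d>0$ such that the sets $\{H_0(\cdot-y_i)\le2d\}$ are disjoint, and let $\mathcal W_i=\{r_i<dR\}$. Choose $\varepsilon=C_1R^{-\alpha}$, with $C_1$ so large that $K\mathcal U\le\varepsilon$ near $\partial\mathcal W_i$, and $U_j\le\varepsilon$ in $\mathcal W_i$ for $j\ne i$. Note that $\varepsilon\le CU_i$ in $\mathcal W_i$. Fix $s\in(0,1)$ with $s\alpha<p'$, and consider the barrier
\[
\bar v\coloneqq U_i+\varepsilon(1+U_i^s)\quad\text{in }\mathcal W_i .
\]
We have $\nabla\bar v=b\nabla U_i$, where $b=1+\varepsilon sU_i^{s-1}\in[1,C]$. By~\eqref{eq:size},
\begin{align*}
-\Delta_p^H\bar v&=b^{p-1}U_i^{\ps-1}+(p-1)s(1-s)\,\varepsilon\,b^{p-2}U_i^{s-2}H^p(\nabla U_i)\\
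&\ge U_i^{\ps-1}+c\,\varepsilon\,U_i^{\ps-2}\,U_i^sr_i^{p'} .
\end{align*}
On the other hand, $\bar v^{\ps-1}\le U_i^{\ps-1}+C\varepsilon U_i^{\ps-2}$. Since $U_i^sr_i^{p'}\to\infty$ as $r_i\to\infty$, we can now fix $\varrho$ so that $-\Delta_p^H\bar v\ge\bar v^{\ps-1}$ in $\mathcal W_i\cap\{r_i\ge\varrho\}$.

For large $R$ we have $v_0=U_i$ in $\{r_i<\varrho\}$, and thus $-\Delta_p^H\bar v\ge g(x,\bar v)$ in all of $\mathcal W_i$. Also, $v_0\le\bar v$ in $\mathcal W_i$ and $v_l\le\bar v$ on $\partial\mathcal W_i$. By comparison and induction, $v_l\le\bar v$ in $\mathcal W_i$ for all $l$. Consequently
\[
U_i\le u_R\le U_i+CR^{-\alpha}\quad\text{in }\mathcal W_i .
\]
So $u_R$ solves~\eqref{eq:kappa} with $\|\kappa-1\|_\infty\le CR^{-\alpha}$, and
\begin{equation}\label{eq:GammaR}
\Gamma(u_R)\le CR^{-\alpha}.
\end{equation}
Together with $u_R\le K\mathcal U$, the same bounds give $\|u_R-\mathcal U\|_{\ps}\to0$. Hence $\int H^p(\nabla u_R)\,dx=\int\kappa u_R^{\ps}dx\to kS_p^n$, and~\eqref{eq:energy} holds for large $R$.

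\smallskip
\noindent\emph{Step 3. The distance.}
In view of~\eqref{eq:GammaR}, it remains to prove that $\liminf_{R\to\infty}R^\alpha\mathrm d_k(u_R)^p>0$. Suppose instead that, along a sequence $R\to\infty$, there are bubbles $V_1,\dots,V_k$ with
\begin{equation}\label{eq:tooclose}
R^\alpha\Big\|\nabla\Big(u_R-\sum_jV_j\Big)\Big\|_p^p\to0 .
\end{equation}
Then $\sum_jV_j(\cdot+Ry_i)\rightharpoonup U[0,\lambda_i]$ in $L^{\ps}$ for each $i$. Along a subsequence, each $V_j(\cdot+Ry_i)$ either has convergent parameters or tends weakly to zero. The first alternative occurs for at least one $j$ when $i$ is given, and for at most one $i$ when $j$ is given. So, after relabeling, the parameters of $V_i(\cdot+Ry_i)$ converge to $(0,\lambda_i)$.

Consequently $R^\alpha\sum_jV_j(R\,\cdot)\to\Psi$ in $C^1_{\rm loc}(\R^n\setminus\{y_1,\dots,y_k\})$. Let $\hat u_R=R^\alpha u_R(R\,\cdot)$. This rescaling multiplies $\|\nabla\cdot\|_p^p$ by $R^\alpha$. Thus~\eqref{eq:tooclose} gives $\nabla\hat u_R\to\nabla\Psi$ in $L^p_{\rm loc}$ away from the poles. Locally uniformly away from the poles, we also have
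\[
0\le-\Delta_p^H\hat u_R=R^nu_R^{\ps-1}(R\,\cdot)=O(R^{-p'}).
\]
Passing to the limit, we find that $\Delta_p^H\Psi=0$ in $\R^n\setminus\{y_1,\dots,y_k\}$. This contradicts Lemma~\ref{lem:nonadd} and completes the proof of Theorem~\ref{th:sharp}. \qed

\end{document}
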